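\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H^{n-1}}
\newcommand{\E}{\mathcal E}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Sharp asymptotics for maximal Steklov eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $n\geq3$, Provenzano proved that the supremum of $|\partial\Omega|^{\frac1{n-1}}\sigma_k(\Omega)$ over smooth bounded domains of $\R^n$ is comparable to $k^{\frac1{n-1}+\frac{n-2}{n(n-1)^2}}$. We prove that the ratio of these two quantities has a limit as $k\to\infty$, and we express the limit through two cell problems. Every asymptotically maximising sequence converges, after normalisation, to a ball, and its boundary measure becomes uniformly distributed inside that ball. We treat a one-parameter family of normalisations, which includes the volume. We also prove upper bounds, valid for every $k$, whose constants are optimal up to a factor $1+O(\frac{\log n}n)$. In particular, the limit above equals $\sqrt{2\pi n/e}\,(1+O(\frac{\log n}n))$.
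\end{abstract}

\maketitle

\section{Introduction and description of the results}

Let $\Omega$ be a smooth, bounded domain in $\R^n$, $n\geq3$. We ask how large the high eigenvalues of the Steklov problem
$$
\begin{cases}
\Delta u=0\,, & {\rm in\ }\Omega\,,\\
\partial_\nu u=\sigma u\,, & {\rm on\ }\partial\Omega
\end{cases}
$$
can be. We list them with multiplicity as $0=\sigma_1(\Omega)<\sigma_2(\Omega)\leq\cdots$, and refer to \cite{CGGS,GiPo} for background. Let $\omega_n$ be the volume of the unit ball, and put
$$
w_n:=\frac{\omega_n}{(2\pi)^n}\,,\qquad I(\Omega):=\frac{|\partial\Omega|}{|\Omega|^{\frac{n-1}n}}\,,\qquad I_n:=n\omega_n^{1/n}.
$$
Thus $I_n$ is the isoperimetric ratio of a ball. For a fixed domain, Weyl's law says that $w_{n-1}|\partial\Omega|\sigma_k(\Omega)^{n-1}/k\to1$.

\smallskip

Bounds which are uniform in $\Omega$ behave differently. Colbois, El Soufi and Girouard \cite{CEG} proved that
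\begin{equation}\label{ceg}
|\Omega|^{\frac1n}I(\Omega)\sigma_k(\Omega)\leq C_nk^{\frac2n}.
\end{equation}
Provenzano \cite{Pr} has recently shown that $|\Omega|^{\frac1n}\sigma_k(\Omega)\leq C_nk^{\frac1{n-1}}$, and deduced that
\begin{equation}\label{prov}
|\partial\Omega|^{\frac1{n-1}}\sigma_k(\Omega)\leq C_nk^{\frac1{n-1}+\frac{n-2}{n(n-1)^2}}.
\end{equation}
Using the homogenisation theorem of Girouard, Henrot and Lagac\'e \cite{GHL}, he also showed that the exponent in \eqref{prov} is attained by perforated balls. This answered Open Problem 5 of \cite{GiPo} in the negative. Among related recent results, Gu and Wan \cite{GW} found the optimal exponent under a diameter normalisation, and Vinokurov \cite{Vi} found the supremum of the left-hand side of \eqref{ceg} for $k=2,3$ and $n\geq7$.

\smallskip

The results of \cite{Pr} determine orders of growth, and lead to the following question:

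\smallskip
{\it do the maximal eigenvalues obey an exact asymptotic law, and what do the extremal domains look like?}
\smallskip

We answer it for all the normalisations that interpolate between the volume and \eqref{ceg}. For $0\leq\theta\leq1$ set
$$
S_k(\theta):=\sup_\Omega|\Omega|^{\frac1n}I(\Omega)^\theta\sigma_k(\Omega)\,,\qquad p:=\frac{1-\theta}{n-1}\,,\qquad q:=\frac{2\theta}n\,,\qquad\gamma:=p+q.
$$
The value $\theta=0$ gives the volume normalisation. The value $\theta=\frac1{n-1}$ gives the perimeter normalisation, and then $\gamma$ is the exponent in \eqref{prov}.

The answer involves two constants. The {\it index} of a quadratic form is the maximal dimension of a subspace on which it is negative definite. Let $Q:=(-\frac12,\frac12)^n$ and $H:=\{x_n<0\}$. A {\it cell} is a connected Lipschitz open set $A\subset\R^n$ which agrees with $H$ outside a compact subset of $Q$. For a cell $A$ and $s>0$, and for $0\leq V\in C_c^\infty(Q)$, we denote by $N_{\rm cell}(A,s)$ and $N_{\rm bulk}(V)$ the indices of
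$$
\int_{A\cap Q}|\nabla u|^2-s\int_{\partial A\cap Q}u^2\ \ {\rm on\ }H^1(A\cap Q)\,,\qquad\int_Q|\nabla u|^2-\int_QVu^2\ \ {\rm on\ }H^1(Q),
$$
respectively. We define
\begin{equation}\label{ab}
a_n:=\inf_{A,s}\frac{N_{\rm cell}(A,s)}{s^{n-1}}\,,\qquad b_n:=\inf_{V\not\equiv0}\frac{N_{\rm bulk}(V)}{(\int_QV)^{n/2}}.
\end{equation}
These are the best constants in P\'olya-type inequalities for a sloshing problem and for a weighted Neumann problem on a cube. Here is our main result, in which $0^0=1$.

\begin{thm}\label{main}
Let $n\geq3$ and $0\leq\theta<1$. Then $a_n$ and $b_n$ are positive, and
\begin{equation}\label{limit}
\lim_{k\to\infty}\frac{S_k(\theta)}{k^\gamma}=L_n(\theta):=\left(\frac p{\gamma a_nI_n}\right)^p\left(\frac q{\gamma b_n}\right)^q.
\end{equation}
Moreover, let $\Omega_k$ be smooth, bounded domains with $|\Omega_k|=1$ and $k^{-\gamma}I(\Omega_k)^\theta\sigma_k(\Omega_k)\to L_n(\theta)$. Let $B$ be a ball of volume one. Then, after suitable translations:
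\begin{itemize}
\item[(i)] $|\Omega_k\triangle B|\to0$;
\item[(ii)] $k^{-\frac{n-2}{n(n-1)}}|\partial\Omega_k|\to\big(\frac q{\gamma b_n}\big)^{\frac2n}\big(\frac{\gamma a_nI_n}p\big)^{\frac1{n-1}}$;
\item[(iii)] if $\theta>0$, the measures $|\partial\Omega_k|^{-1}\HH|_{\partial\Omega_k}$ converge weakly to the Lebesgue measure on $B$.
\end{itemize}
\end{thm}

For the perimeter normalisation, \eqref{limit} reads as follows.

\begin{cor}
For $n\geq3$,
$$
\lim_{k\to\infty}\frac{\sup_\Omega|\partial\Omega|^{\frac1{n-1}}\sigma_k(\Omega)}{k^{\frac1{n-1}+\frac{n-2}{n(n-1)^2}}}=\left(\frac{n(n-2)}{(n^2-2)a_nI_n}\right)^{\frac{n-2}{(n-1)^2}}\left(\frac{2(n-1)}{(n^2-2)b_n}\right)^{\frac2{n(n-1)}}.
$$
\end{cor}

In the examples of \cite{Pr} the ball is a convenient choice, and the holes are evenly spread by construction. Theorem \ref{main} shows that, on the macroscopic scale, both features are forced by optimality.

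\smallskip

The variational description \eqref{ab} raises a second question:

\smallskip
{\it how large is the limit, and is there a bound with nearly the same constant for every $k$?}
\smallskip

\begin{thm}\label{main2}
There is an absolute constant $C$ such that, for all $n\geq3$, $0\leq\theta\leq1$ and $k\geq2$,
\begin{equation}\label{explicit}
S_k(\theta)\leq\left(1+C\frac{\log n}n\right)\left(\frac{2\pi n}e\right)^{\frac{1+\theta}2}(k-1)^\gamma.
\end{equation}
For $\theta<1$ we also have $L_n(\theta)\geq(1-C\frac{\log n}n)(\frac{2\pi n}e)^{\frac{1+\theta}2}$.
\end{thm}

Hence the best constants in \eqref{prov} and in the volume-normalised bound are both $\sqrt{2\pi n/e}\,(1+O(\frac{\log n}n))$. For comparison, the proof of the volume-normalised bound in \cite{Pr} gives a constant of at least $2^{3n+3}$. We do not determine the exact values of $a_n$ and $b_n$ in any fixed dimension; see Remark \ref{open}.

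\smallskip

Let us describe the mechanism. Suppose that $s$ is large, that $\Omega$ is close to a set $E$, and that $s^{-\frac{n-2}n}\HH|_{\partial\Omega}$ is close to $\beta\,dx$. We show that the number of eigenvalues below $s$ is then at least about
$$
s^{n-1}\Big(a_nP(E)+b_n\int_E\beta^{n/2}\Big),
$$
where $P$ denotes the perimeter. The isoperimetric and Jensen inequalities select a ball and a constant $\beta$. A construction which combines P\'olya's tiling argument \cite{Po} with perforations as in \cite{GHL,GKL} gives the matching upper bound. The competition between a boundary term and an interior term already appears, for the examples, in \cite{Pr}. The main difficulty here is that nothing is known about $\partial\Omega$ at small scales. We overcome it by a surgery which turns an arbitrary domain close to a half-space into a cell, at a small cost in eigenvalues.

The a priori estimates rest on two further ideas. The first is to iterate Kr\"oger's plane wave argument \cite{Kr}; this replaces the metric decompositions of \cite{GNY} used in \cite{CEG}. The second is to adapt the exponential test function of Giorgi and Smits \cite{GS} to a perimeter-minimising hull of $\Omega$.

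\smallskip

Section \ref{s2} contains the proof of Theorem \ref{main}, and Section \ref{s3} that of Theorem \ref{main2}. The five lemmas stated in Section \ref{s2} are proved in Section \ref{s4}.

\section{Proof of Theorem \ref{main}}\label{s2}

\subsection{Counting functions}
For $s>0$ let
$$
\E_{\Omega,s}(u):=\int_\Omega|\nabla u|^2-s\int_{\partial\Omega}u^2.
$$
Its index on $H^1(\Omega)$ is $N(\Omega,s):=\#\{j:\sigma_j(\Omega)<s\}$. In particular, $\sigma_k(\Omega)\geq s$ if and only if $N(\Omega,s)\leq k-1$. For an open set $U\subset\R^n$, let $N(\Omega,s;U)$ be the index of $\E_{\Omega,s}$ on the Lipschitz functions with compact support in $U$. We use three elementary facts.
\begin{itemize}
\item[(F1)] If $U_i$ are disjoint open subsets of $U$, then $\sum_iN(\Omega,s;U_i)\leq N(\Omega,s;U)\leq N(\Omega,s)$.
\item[(F2)] If $\E(u)\geq\sum_i\E_i(T_iu)$ for quadratic forms $\E,\E_i$ and linear maps $T_i$, then the index of $\E$ is at most the sum of the indices of the $\E_i$.
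\item[(F3)] Let $D$ be a bounded Lipschitz domain, and let $\Gamma\subset\partial D$ be covered by $M$ balls of radius $1/s$. Then $\int_D|\nabla u|^2-s\int_\Gamma u^2$ has index at most $CM$, where $C$ depends only on $n$ and on the Lipschitz character of the dilated set $sD$.
\end{itemize}
Fact (F2) holds because a form of index $m$ is non-negative on a subspace of codimension $m$. Fact (F3) follows from (F2) and the trace inequality, applied on boundary charts of size comparable to $1/s$ with bounded overlap.

\subsection{A priori estimates}
Put $\kappa_n:=\frac{n^2}{n^2-4}(\frac n2)^{\frac2{n-2}}$. Note that $\kappa_n^{n/2}\leq Cn$ with $C$ absolute.

\begin{lem}\label{waves}
Let $D$ be a bounded Lipschitz domain. Let $\mu$ be either $s\HH|_{\partial D}$ or $V\,dx$ with $V\geq0$ bounded. Let $N$ be the index of $\int_D|\nabla u|^2-\int u^2d\mu$ on $H^1(D)$. Then every $\chi\in H^1(D)$ with $0\leq\chi\leq1$ satisfies
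$$
\int\chi^2d\mu\leq\int_D|\nabla\chi|^2+\kappa_n\left(\frac N{w_n}\right)^{\frac2n}\left(\int_D\chi^2\right)^{1-\frac2n}.
$$
\end{lem}

\begin{lem}\label{hull}
There is an absolute constant $C_0\geq1$ with the following property. For every smooth, bounded domain $\Omega$ and every $s>0$ there is a bounded set $E$ such that
$$
P(E)\leq\frac{C_0n^4N(\Omega,s)}{w_ns^{n-1}}\,,\qquad|\Omega\setminus E|\leq\frac{C_0nN(\Omega,s)}{w_ns^n}\,,\qquad|E\setminus\Omega|\leq\frac{n|\partial\Omega|}s.
$$
\end{lem}

These lemmas imply that
\begin{equation}\label{apriori}
|\Omega|^{\frac{n-1}n}s^{n-1}\leq\frac{2C_0n^4}{w_n}N(\Omega,s)\,,\qquad|\Omega|^{1-\frac n2}(s|\partial\Omega|)^{\frac n2}\leq\frac{\kappa_n^{n/2}}{w_n}N(\Omega,s).
\end{equation}
The second inequality is Lemma \ref{waves} with $\chi=1$. For the first one, scale so that $|\Omega|=1$. If $|E|\geq\frac12$, then $P(E)\geq\frac12$ by the isoperimetric inequality, and we use the bound on $P(E)$. Otherwise $|\Omega\setminus E|\geq\frac12$, so $s^n\leq2C_0nN(\Omega,s)/w_n$. The right-hand side is at least $1$, hence it also bounds $s^{n-1}$.

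\subsection{The surface and bulk contributions}
The next two lemmas are local lower bounds for the counting function. The third one is the matching construction.

\begin{lem}\label{surface}
For every $\eps>0$ there is $\eta>0$ such that
$$
N(\Omega,s;Q)\geq(a_n-\eps)s^{n-1}
$$
whenever $s\geq1/\eta$ and $\Omega$ is a smooth, bounded domain with $|(\Omega\triangle H)\cap Q|\leq\eta$.
\end{lem}

\begin{lem}\label{bulk}
Let $Q'$ be an open cube, let $\chi\in C_c^\infty(Q')$ with $0\leq\chi\leq1$, and let $\eps>0$. There is a constant $C$, independent of the smooth, bounded domain $\Omega$ and of $s>0$, such that
$$
N(\Omega,s;Q')\geq b_n|Q'|^{1-\frac n2}\left(\frac s{1+3\eps}\int_{\partial\Omega}\chi^2\right)^{\frac n2}-C.
$$
\end{lem}

\begin{lem}\label{construction}
Let $m\geq0$ and $0<\eps<1$. For every sufficiently large $s$ there is a smooth, bounded domain $\Omega$ with $\big||\Omega|-1\big|\leq\eps$, $|\partial\Omega|\geq(1-\eps)ms^{\frac{n-2}n}$ and
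$$
N(\Omega,(1-\eps)s)\leq(a_nI_n+b_nm^{n/2}+\eps)s^{n-1}.
$$
\end{lem}

We can now check that the constants are positive. More precisely,
\begin{equation}\label{bounds}
\frac{w_n}{2C_0n^4I_n}\leq a_n\leq w_{n-1}\,,\qquad\kappa_n^{-n/2}w_n\leq b_n\leq w_n.
\end{equation}
The lower bound for $a_n$ follows from \eqref{apriori} and Lemma \ref{construction} with $m=0$. The lower bound for $b_n$ is Lemma \ref{waves} with $D=Q$ and $\chi=1$. The upper bounds follow from Weyl's law. For $a_n$, take $A=H$ and let $s\to\infty$. For $b_n$, take $V=tV_0$, let $t\to\infty$, and then let $V_0$ increase to $1$.

\subsection{The global lower bound}

\begin{prop}\label{global}
Let $\Omega_j$ be smooth, bounded domains of volume one, and let $s_j\to\infty$. Put $\mu_j:=s_j^{-\frac{n-2}n}\HH|_{\partial\Omega_j}$. Suppose that $s_j^{1-n}N(\Omega_j,s_j)\to\Lambda<\infty$ and $\mu_j(\R^n)\to m<\infty$. Then
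\begin{equation}\label{lower}
\Lambda\geq a_nI_n+b_nm^{n/2}.
\end{equation}
If equality holds, then along a subsequence and after translations $|\Omega_j\triangle B|\to0$ and $\mu_j\rightharpoonup m1_B\,dx$.
\end{prop}

\begin{proof}
We pass to subsequences without relabelling.

\smallskip

{\bf Step 1.} We extract limit sets by concentration-compactness \cite{Li}. Lemma \ref{hull} gives sets $E_j$ with bounded perimeters and $|E_j\triangle\Omega_j|\to0$. The Sobolev inequality in $BV$ on the cubes $T$ of the unit lattice yields
$$
\sum_T|E_j\cap T|^{\frac{n-1}n}\leq C(P(E_j)+|E_j|)\leq C.
$$
Therefore the $M$ cubes carrying most volume contain all of $E_j$ except for a volume $CM^{-\frac1{n-1}}$. Order the cubes by the volume they carry, and group them according to whether their mutual distances stay bounded as $j\to\infty$. A diagonal argument and compactness in $BV$ give at most countably many sequences of points $z_j^i$, and sets $E^i$ of finite perimeter, such that
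$$
|z_j^i-z_j^l|\to\infty\ \ (i\neq l)\,,\qquad\Omega_j-z_j^i\to E^i\ {\rm in\ }L^1_{\rm loc}\,,\qquad\sum_i|E^i|=1.
$$
We may also assume that the corresponding translates of $\mu_j$ converge vaguely to measures $\mu^i$.

\smallskip

{\bf Step 2.} We show that no boundary measure is lost. By Lemma \ref{waves},
\begin{equation}\label{local}
\int\chi^2d\mu_j\leq o(1)+C\Big(\int_{\Omega_j}\chi^2\Big)^{1-\frac2n},
\end{equation}
uniformly over functions $0\leq\chi\leq1$ with a given Lipschitz constant. It follows that $\mu^i(K)\leq C|E^i\cap K|^{1-\frac2n}$ for every compact set $K$. Thus $\mu^i=\beta^i\,dx$, with $\beta^i=0$ outside $E^i$.

Next let $\zeta$ be a cut-off function with compact support, equal to $1$ on $B(0,\rho)$. Apply \eqref{local} to $\chi=1-\sum_{i\leq M}\zeta(\cdot-z_j^i)$, for large $j$. We obtain
$$
m\leq\sum_{i\leq M}\int\beta^i+C\Big(1-\sum_{i\leq M}|E^i\cap B(0,\rho)|\Big)^{1-\frac2n}.
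$$
Letting $\rho$ and $M$ increase, we get $m\leq\sum_i\int\beta^i$. The reverse inequality is clear, so equality holds.

\smallskip

{\bf Step 3.} Fix $i$, translate by $z_j^i$, and write $E,\beta$ for $E^i,\beta^i$. We claim that for every $\lambda<a_nP(E)+b_n\int\beta^{n/2}$ there is a bounded open set $U$ with
\begin{equation}\label{profile}
\liminf_{j\to\infty}s_j^{1-n}N(\Omega_j,s_j;U)\geq\lambda.
\end{equation}
Fix $\eps\in(0,\frac12)$ and let $\eta$ be given by Lemma \ref{surface}. At a point of the reduced boundary $\partial^*E$, consider closed cubes centred at that point with a face orthogonal to the normal. By De Giorgi's blow-up theorem \cite{Ma}, every such cube of sufficiently small side $\ell$ has two properties. It carries a perimeter between $(1-\eps)\ell^{n-1}$ and $(1+\eps)\ell^{n-1}$, and in it $E$ differs from a half-cube by a volume less than $\eta\ell^n$.

Vitali's covering theorem for $\HH$ \cite[Theorem 1.10]{Fa} provides finitely many disjoint cubes of this kind, with sides $\ell_h\leq\ell_0$ as small as we wish, such that
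$$
\frac{P(E)-\eps}{1+\eps}\leq\sum_h\ell_h^{n-1}\leq2P(E).
$$
Their total volume is at most $2\ell_0P(E)$. By scaling and Lemma \ref{surface}, for large $j$ the $h$-th cube contributes at least $(a_n-\eps)(\ell_hs_j)^{n-1}$ to the counting function.

Let $O$ be the complement of these cubes. By Lemma \ref{bulk}, every open cube $Q'\subset O$ satisfies
$$
\liminf_{j\to\infty}s_j^{1-n}N(\Omega_j,s_j;Q')\geq b_n|Q'|\Big(\frac1{|Q'|}\int_{Q'}\beta\Big)^{\frac n2}.
$$
By Lebesgue's differentiation theorem and Fatou's lemma, the sums of the right-hand sides over finite disjoint families of cubes have supremum at least $b_n\int_O\beta^{n/2}$. This last quantity tends to $b_n\int\beta^{n/2}$, finite or not, as $\ell_0\to0$. Adding the contributions by (F1) proves \eqref{profile}.

\smallskip

{\bf Step 4.} For finitely many values of $i$, the translates of the sets $U$ are disjoint when $j$ is large. Hence (F1), the isoperimetric inequality and Jensen's inequality give
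$$
\Lambda\geq\sum_i\Big(a_nP(E^i)+b_n\int_{E^i}(\beta^i)^{n/2}\Big)\geq a_nI_n\sum_i|E^i|^{\frac{n-1}n}+b_nm^{n/2}\geq a_nI_n+b_nm^{n/2}.
$$
Suppose that equality holds. Since $a_n,b_n>0$, only one $E^i$ has positive measure, it is a ball, and $\beta^i=m$ on it. The volumes converge, so the convergence of the sets holds in $L^1(\R^n)$. The total masses converge, so the convergence of the measures is weak.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{main}}
We begin with the lower bound in \eqref{limit}. Choose $m$ so that $b_nm^{n/2}=\frac qpa_nI_n$. For large $k$, define $s$ by $(a_nI_n+b_nm^{n/2}+\eps)s^{n-1}=k-1$. The domain of Lemma \ref{construction} then has $\sigma_k\geq(1-\eps)s$. Note that $1+\theta\frac{n-2}n=(n-1)\gamma$. Letting $k\to\infty$ and then $\eps\to0$, we obtain
$$
\liminf_{k\to\infty}\frac{S_k(\theta)}{k^\gamma}\geq\frac{m^\theta}{(a_nI_n+b_nm^{n/2})^\gamma}=L_n(\theta).
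$$

Conversely, let $|\Omega_k|=1$ and $s_k:=\sigma_k(\Omega_k)$, and put
$$
X_k:=\frac{a_nI_ns_k^{n-1}}k\,,\qquad Y_k:=\frac{b_n(s_k|\partial\Omega_k|)^{n/2}}k.
$$
Then
\begin{equation}\label{XY}
k^{-\gamma}I(\Omega_k)^\theta s_k=\Big(\frac{X_k}{a_nI_n}\Big)^p\Big(\frac{Y_k}{b_n}\Big)^q.
\end{equation}
Since $N(\Omega_k,s_k)<k$, the sequences $X_k$ and $Y_k$ are bounded by \eqref{apriori}. Take a subsequence along which \eqref{XY} has a positive limit and $(X_k,Y_k)\to(X,Y)$. As $p>0$, we have $X>0$, and therefore $s_k\to\infty$. Along a further subsequence, Proposition \ref{global} applies with
$$
\Lambda\leq\frac{a_nI_n}X\,,\qquad b_nm^{n/2}=\frac{a_nI_nY}X.
$$
It gives $X+Y\leq1$. On this triangle, $X^pY^q$ is maximal exactly at $(p/\gamma,q/\gamma)$. This proves \eqref{limit}.

If \eqref{XY} tends to $L_n(\theta)$, then necessarily $(X,Y)=(p/\gamma,q/\gamma)$, which gives (ii). In this case $X+Y=1$, so equality holds in \eqref{lower}; moreover $m>0$ if $\theta>0$. Hence every subsequence has a further subsequence satisfying (i) and (iii) after translations. If we translate each $\Omega_k$ so as to minimise $|\Omega_k\triangle B|$, then (i) and (iii) hold for the whole sequence. \qed

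\section{Proof of Theorem \ref{main2}}\label{s3}

Let $|\Omega|=1$ and $s=\sigma_k(\Omega)$. Write $I(\Omega)^\theta s=s^{1-\theta}(s|\partial\Omega|)^\theta$, and use \eqref{apriori} with $N(\Omega,s)\leq k-1$. This gives
$$
S_k(\theta)\leq\Big(\frac{2C_0n^4}{w_n}\Big)^p\Big(\frac{\kappa_n^{n/2}}{w_n}\Big)^q(k-1)^\gamma.
$$
On the other hand, $(p/\gamma)^p(q/\gamma)^q\geq2^{-\gamma}$. For $\theta<1$, the upper bounds in \eqref{bounds} therefore yield
$$
L_n(\theta)\geq2^{-\gamma}(w_{n-1}I_n)^{-p}w_n^{-q}.
$$
By Stirling's formula, each of the numbers $w_n^{-1/n}$, $w_n^{-1/(n-1)}$ and $(w_{n-1}I_n)^{-1/(n-1)}$ equals $\sqrt{2\pi n/e}\,(1+O(\frac{\log n}n))$. Since $\gamma\leq\frac2n$, the factors $(2C_0n^4)^p$, $\kappa_n^{nq/2}$ and $2^{-\gamma}$ are all $1+O(\frac{\log n}n)$, uniformly in $\theta$. Both assertions follow, because $(n-1)p+nq=1+\theta$. \qed

\section{Proof of Lemmas \ref{waves}, \ref{hull}, \ref{surface}, \ref{bulk} and \ref{construction}}\label{s4}

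\subsection{Proof of Lemma \ref{waves}}
Let $\E(u):=\int_D|\nabla u|^2-\int|u|^2d\mu$. Its index on complex-valued functions is still $N$. We may assume that $N\geq1$ and $v:=\int_D\chi^2>0$.

We first show that for every $R>0$ there is $\chi'\in H^1(D)$ with
\begin{equation}\label{step}
0\leq\chi'\leq\chi\,,\qquad\int_D\chi'^2\leq\frac N{w_nR^n}\,,\qquad\E(\chi')\leq\E(\chi)+\frac n{n+2}R^2\int_D\chi^2.
\end{equation}
Equip the ball $B(0,R)$ with its normalised Lebesgue measure $d\bar\xi$, and set
$$
Tf(x):=\chi(x)\int f(\xi)e^{i\xi\cdot x}d\bar\xi\,,\qquad f\in L^2(d\bar\xi).
$$
For any orthonormal basis $(f_l)$, Parseval's identity gives
$$
\sum_l|Tf_l|^2=\chi^2\,,\qquad\sum_l|\nabla Tf_l|^2=|\nabla\chi|^2+\frac n{n+2}R^2\chi^2.
$$
Thus $T$ is a Hilbert--Schmidt operator into $H^1(D)$. The form $\E(Tf)$ is therefore represented by a self-adjoint trace class operator, whose trace is the right-hand side of the last inequality in \eqref{step}.

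Choose $(f_l)$ to be an eigenbasis of this operator. At most $N$ eigenvalues are negative. Define $\chi':=(\sum'|Tf_l|^2)^{1/2}$, where $\sum'$ runs over the negative eigenvalues. Clearly $\chi'\leq\chi$. Since $|\nabla\chi'|^2\leq\sum'|\nabla Tf_l|^2$, we have $\E(\chi')\leq\sum'\E(Tf_l)$, and this is at most the trace. Finally, Plancherel's theorem and $\chi\leq1$ give $\int_D|Tf_l|^2\leq(w_nR^n)^{-1}$. This proves \eqref{step}.

\smallskip

We now iterate. Put $t:=(n/2)^{\frac n{n-2}}$ and $\chi_0:=\chi$. Obtain $\chi_{j+1}$ from $\chi_j$ by \eqref{step}, with $R^n=t^{j+1}N/(w_nv)$. Then $\int_D\chi_j^2\leq vt^{-j}$, and
$$
\E(\chi_j)\leq\E(\chi)+\frac n{n+2}\Big(\frac N{w_n}\Big)^{\frac2n}v^{1-\frac2n}\sum_{l\geq0}t^{\frac{2(l+1)}n-l}=\E(\chi)+\kappa_n\Big(\frac N{w_n}\Big)^{\frac2n}v^{1-\frac2n}.
$$
As $0\leq\chi_j\leq1$, the sequence $\chi_j$ is bounded in $H^1(D)$, and it tends to zero in $L^2(D)$. The map $H^1(D)\to L^2(\mu)$ is compact, so $\int\chi_j^2d\mu\to0$. Hence $\liminf\E(\chi_j)\geq0$, and the lemma follows. \qed

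\subsection{Proof of Lemma \ref{hull}}
Put $h:=s/n$. Let $G$ minimise $P(G)+h|G|$ among the sets containing $\Omega$. A bounded minimiser exists, because intersecting with a ball containing $\Omega$ increases neither term. Comparison with $\Omega$ gives
\begin{equation}\label{excess}
|G\setminus\Omega|\leq|\partial\Omega|/h.
\end{equation}

We record the regularity of $G$. Extend the unit normal of $\partial\Omega$ to a smooth vector field of length at most one. The divergence theorem gives $P(\Omega)\leq P(F\cap\Omega)+C_\Omega|\Omega\setminus F|$ for every set $F$. Comparing $G$ with $F\cup\Omega$ and using the submodularity of the perimeter, we obtain
$$
P(G)\leq P(F)+(C_\Omega+h)|F\triangle G|.
$$
By the density estimates for such almost minimisers \cite[Chapter 21]{Ma}, we may take $G$ open, with $\partial G$ equal to the support of its perimeter measure and $\HH(\partial G\setminus\partial^*G)=0$. The same estimates imply that the Minkowski content of $\partial G$ is $P(G)$ \cite[Theorem 2.104]{AFP}. Each one-sided lower Minkowski content is at least $P(G)$, by the coarea formula and lower semicontinuity. Therefore, with $\delta:={\rm dist}(\cdot,\R^n\setminus G)$,
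\begin{equation}\label{mink}
\lim_{\eps\to0}\eps^{-1}|\{0<\delta<\eps\}|=P(G).
\end{equation}
We write $\phi:=e^{-2s\delta}$ and $g(\tau):=\frac{h^2\tau}{n-1+h\tau}$. Steps 1 and 2 below form a comparison argument of the type used in \cite{CC}.

\smallskip

{\bf Step 1.} Let $\psi$ be smooth near $y\in\partial G$, with $\psi(y)=0$, $\nabla\psi(y)\neq0$ and $\{\psi>0\}\subset G$ near $y$. We claim that $X:=\nabla\psi/|\nabla\psi|$ satisfies ${\rm div}X(y)\leq h$.

Suppose not. Replace $\psi$ by $\psi-|x-y|^4$, and take a small ball $B(y,r)$ on whose closure ${\rm div}X>h$. For a generic $\eta\in(0,r^4)$ let $S:=\{\psi>-\eta\}\cap B(y,r)$. The set $S\setminus G$ has positive measure and is compactly contained in $B(y,r)$. The outer normal of $S$ along $\partial S\setminus G$ is $-X$. Hence the divergence theorem gives
$$
h|S\setminus G|<\int_{S\setminus G}{\rm div}X\leq\HH(\partial G\cap S)-\HH(\partial S\setminus G)=P(G)-P(G\cup S).
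$$
This contradicts the minimality of $G$.

\smallskip

{\bf Step 2.} We prove that $\sum_i\partial_{ii}^2\delta\leq h-g(\delta)$ in $G$, in the sense of distributions. The function $\delta$ is locally semiconcave in $G$. It therefore suffices to check the inequality at a point $x_0$ where $\delta$ has a second order expansion.

Let $y$ be the point of $\partial G$ nearest to $x_0$, and put $d:=\delta(x_0)$, $e:=\nabla\delta(x_0)=(x_0-y)/d$ and $\alpha:=1+\frac{hd}{n-1}$. Let $\psi_0$ be the second order Taylor polynomial of $\delta$ at $x_0$ minus $\eta|x-x_0|^2$, with $\eta>0$, so that $\psi_0\leq\delta$ near $x_0$. For $z$ near $y$ set
$$
x(z):=x_0+\alpha(z-y)\,,\qquad\psi(z):=\psi_0(x(z))-|x(z)-z|.
$$
Then $\psi\leq\delta$, $\psi(y)=0$ and $\nabla\psi(y)=e$. By Step 1, the trace of $D^2\psi(y)$ on $e^\perp$ is at most $h$. Also $D^2\delta(x_0)(e,e)=0$, because $\delta$ is affine on the segment from $y$ to $x_0$. Letting $\eta\to0$, we find
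$$
\alpha^2\,{\rm tr}\,D^2\delta(x_0)\leq h+(\alpha-1)^2\frac{n-1}d=\alpha h.
$$
Since $h/\alpha=h-g(d)$, the claim follows.

Now test this inequality with $\min\{\delta/\eps,1\}\phi$ and let $\eps\to0$. Using \eqref{mink} and $|\nabla\delta|=1$ a.e.\ in $G$, we obtain
\begin{equation}\label{A}
P(G)\geq\int_G\big(2s-h+g(\delta)\big)\phi.
\end{equation}

\smallskip

{\bf Step 3.} For $\tau>0$ let $G_\tau:=\{\delta>\tau\}$. Comparing $G$ with $\Omega\cup G_\tau$ gives
$$
P(G)+h|G\setminus(\Omega\cup G_\tau)|\leq\HH(\partial\Omega\cap\{\delta\leq\tau\})+\HH(\{\delta=\tau\}\setminus\Omega).
$$
Multiply by $2se^{-2s\tau}$ and integrate in $\tau$. The coarea formula yields
$$
P(G)\leq\int_{\partial\Omega}\phi+(2s-h)\int_{G\setminus\Omega}\phi.
$$
Put $v:=\int_\Omega\phi$ and $M:=\int_Gg(\delta)\phi$. Together with \eqref{A}, the last inequality gives
$$
\int_{\partial\Omega}\phi\geq(2s-h)v+M.
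$$
We apply Lemma \ref{waves} to $\chi=e^{-s\delta}$, for which $\int_\Omega|\nabla\chi|^2=s^2v$. With $N=N(\Omega,s)$, we get
$$
\Big(1-\frac1n\Big)s^2v+sM\leq\kappa_n\Big(\frac N{w_n}\Big)^{\frac2n}v^{1-\frac2n}.
$$
Consequently
$$
v+\frac Ms\leq\Big(\frac{n\kappa_n}{n-1}\Big)^{\frac n2}\frac N{w_ns^n}\leq\frac{CnN}{w_ns^n},
$$
with $C$ absolute. On the interval $[\frac1{2s},\frac1s]$ we have $g\geq s/(2n^3)$. By the coarea formula, some $\tau$ in this interval satisfies $P(G_\tau)\leq4e^2n^3M$. For the same $\tau$ we have $|\Omega\setminus G_\tau|\leq e^2v$. In view of \eqref{excess}, the set $E:=G_\tau$ has the required properties. \qed

\subsection{Proof of Lemma \ref{surface}}
It suffices to consider a sequence of pairs $(\Omega,s)$ along which
$$
s\to\infty\,,\qquad|(\Omega\triangle H)\cap Q|\to0\,,\qquad N:=N(\Omega,s;Q)=O(s^{n-1}),
$$
and to prove that $\liminf s^{1-n}N\geq a_n$. We omit the index of the sequence.

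\smallskip

{\bf Step 1.} We need a density estimate, similar to \cite[Lemma 4.1]{BBG}. We claim that there is $R_0=R_0(n)$ with the following property. If $s\rho\geq R_0$, if $\Omega$ meets $B(x,\rho/2)$, and if $|\Omega\cap B(x,\rho)|\leq\frac12|B(x,\rho/2)|$, then
\begin{equation}\label{density}
N(\Omega,s;B(x,\rho))\geq1.
\end{equation}
Suppose that \eqref{density} fails. Put $t_l:=\frac\rho2(1+2^{-l})$ and $y_l:=\rho^{-n}|\Omega\cap B(x,t_l)|$. The form $\E_{\Omega,s}$ is non-negative on a cut-off function between the radii $t_{l+1}$ and $t_l$. Combining this with the relative isoperimetric inequality in $B(x,t_{l+1})$, we get
$$
y_{l+1}^{\frac{n-1}n}\leq\frac{C4^l}{s\rho}y_l\,,\qquad y_0\leq\omega_n.
$$
If $s\rho$ is large, induction gives $y_l\leq\omega_n4^{-nl}$. Then $\Omega$ does not meet $B(x,\rho/2)$, a contradiction.

\smallskip

{\bf Step 2.} We choose where to cut. Fix $\eps\in(0,\frac18)$, then $R\geq R_0$, and then a small $\eta>0$, to be specified in Step 4. Put $r:=R/s$. In this proof, $o(\cdot)$ and $O(\cdot)$ refer to $s\to\infty$ with $\eps,R,\eta$ fixed.

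Let $Q_t:=(-t,t)^n$, and let $Z_t$ be the open $8r$-neighbourhood of $\partial Q_t$. There are at least $c\eps/r$ values $t\in(\frac12-2\eps,\frac12-\eps)$ for which the sets $Z_t\subset Q$ are disjoint. By (F1), one of them satisfies
\begin{equation}\label{slice}
|(\Omega\triangle H)\cap Z_t|=o(s^{-1})\,,\qquad N(\Omega,s;Z_t)=O(s^{n-2}).
\end{equation}
Take a maximal $r$-separated set $\{x_i\}$ in $\partial Q_t$. It has at most $C_nr^{1-n}$ points, and the balls $B(x_i,8r)$ have overlap at most $M=M(n)$. Discard the points for which $B(x_i,4r)$ does not meet $H\cup\Omega$. Call a remaining index $i$ {\it good} if $B(x_i,8r)\subset H$ and $|B(x_i,4r)\setminus\Omega|\leq\eta r^n$, and {\it bad} otherwise.

There are only $o(s^{n-1})$ bad indices. Indeed, $O(s^{n-2})$ of the balls $B(x_i,8r)$ meet $\partial H$. For every other bad index, Step 1 shows that one of two things happens: either $B(x_i,8r)$ contains a volume at least $c(n,\eta)r^n$ of $\Omega\triangle H$, or $N(\Omega,s;B(x_i,8r))\geq1$. By \eqref{slice}, (F1) and the bounded overlap, these alternatives occur $o(s^{n-1})$ and $O(s^{n-2})$ times respectively.

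\smallskip

{\bf Step 3.} We build a cell. Choose balls $B_i=B(x_i,\rho_i)$ with $3r<\rho_i<4r$, one after the other, subject to two conditions.
\begin{itemize}
\item If $i$ is good, then $\HH(\partial B_i\setminus\Omega)\leq2\eta r^{n-1}$.
\item The spheres $\partial B_i$ are in general position together with $\partial\Omega$, and also together with $\partial H$.
\end{itemize}
The first condition holds for a set of radii of measure at least $r/2$. The second holds for almost every radius, by Sard's theorem. Define
$$
F:=\bigcup_iB_i\,,\qquad A:=(\Omega\cap Q_t)\cup(H\setminus\overline{Q_t})\cup F.
$$
Every point of $\overline\Omega\cup\overline H$ within distance $r$ of $\partial Q_t$ belongs to $F$. Hence, near each of its boundary points, $A$ is a finite union of smooth sets with linearly independent normals. Thus $A$ is Lipschitz, and it agrees with $H$ outside a compact subset of $Q$. Deleting the bounded components of $A$ produces a cell and does not increase the index. Therefore, by \eqref{ab}, the form
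$$
\mathcal F(u):=(1+2\eps)\int_{A\cap Q}|\nabla u|^2-s\int_{\partial A\cap Q}u^2
$$
has index at least $a_n(s/(1+2\eps))^{n-1}$.

\smallskip

{\bf Step 4.} We bound the same index from above; it suffices to consider smooth $u$. Put
$$
\chi:=\min\{1,r^{-1}{\rm dist}(\cdot,\R^n\setminus Q_t)\}\,,\qquad D:=(H\cap Q)\setminus\overline{Q_t}\,,\qquad\Gamma:=(\partial H\cap Q)\setminus Q_t,
$$
and $\Sigma_i:=\partial A\cap\partial B_i$. The set $\partial A\cap Q$ is covered by $\partial\Omega\cap\{\chi=1\}$, by $\Gamma$ and by the $\Sigma_i$. Since $\nabla\chi=0$ a.e.\ in $\Omega\setminus F$,
$$
\int_\Omega|\nabla(\chi u)|^2\leq(1+\eps)\int_{\Omega\cap Q_t}|\nabla u|^2+\frac2{\eps r^2}\int_Fu^2.
$$
It follows that
\begin{multline}\label{split}
\mathcal F(u)\geq\E_{\Omega,s}(\chi u)+\Big[\int_D|\nabla u|^2-s\int_\Gamma u^2\Big]\\
+\sum_i\Big[\frac\eps M\int_{B_i}|\nabla u|^2-\frac2{\eps r^2}\int_{B_i}u^2-s\int_{\Sigma_i}u^2\Big].
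\end{multline}
The first term has index at most $N$. By (F3), the second has index at most $C_n\eps s^{n-1}$ for large $s$. After rescaling $B_i$ to the unit ball $\mathbb B$, the $i$-th bracket in the sum is bounded below by a positive multiple of
$$
\frac\eps M\int_{\mathbb B}|\nabla u|^2-\frac{32}\eps\int_{\mathbb B}u^2-4R\int_\Sigma u^2\,,\qquad\Sigma\subset\partial\mathbb B.
$$
This form always has index at most $C(n,\eps,R)$.

If $i$ is good, then $\Sigma_i\subset\partial B_i\setminus\Omega$, because $\Omega\cap H\subset A$. So $|\Sigma|\leq2\eta$ in this case. The Sobolev trace inequality and H\"older's inequality give
$$
\int_\Sigma u^2\leq C_n\eta^{\frac1{n-1}}\|u\|^2_{H^1(\mathbb B)}.
$$
We choose $\eta$ so that $4RC_n\eta^{\frac1{n-1}}\leq\frac\eps{2M}$. Then each good bracket has index at most a constant $C(n,\eps)$, which does not depend on $R$. Applying (F2) to \eqref{split}, we conclude that
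$$
\frac{a_n}{(1+2\eps)^{n-1}}\leq s^{1-n}N+C_n\eps+C(n,\eps)R^{1-n}+o(1).
$$
Let $s\to\infty$, then $R\to\infty$, and finally $\eps\to0$. \qed

\subsection{Proof of Lemma \ref{bulk}}
Let $\mu:=s\chi^2\HH|_{\partial\Omega}$. The trace on $\partial\Omega$ is bounded on $H^{3/4}(\R^n)$, and
$$
\|u(\cdot+y)-u\|_{H^{3/4}}\leq C|y|^{1/4}\|u\|_{H^1}.
$$
Hence a sufficiently fine mollification $V\in C_c^\infty(Q')$ of $\mu$ satisfies $\int V=\mu(Q')$ and
$$
\int Vu^2\leq\int u^2d\mu+\eps\|u\|^2_{H^1(Q')}\qquad{\rm for\ all\ }u\in H^1(Q').
$$
Expanding $|\nabla(\chi u)|^2$, we obtain
$$
(1+3\eps)\int_{Q'}|\nabla u|^2-\int_{Q'}Vu^2\geq\E_{\Omega,s}(\chi u)+\Big[\eps\int_{Q'}|\nabla u|^2-C(\eps,\chi)\int_{Q'}u^2\Big].
$$
By \eqref{ab} and scaling, the left-hand side has index at least $b_n|Q'|^{1-\frac n2}(\mu(Q')/(1+3\eps))^{n/2}$. The bracket has a finite index which does not depend on $\Omega$ or $s$. We conclude by (F2). \qed

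\subsection{Proof of Lemma \ref{construction}}
Fix $\eps'\in(0,\eps)$, to be taken small. Choose a convex polytope $\Pi$ with $|\Pi|=1$ and $|\partial\Pi|\leq I_n+\eps'$. Choose also a cell $A$, a number $s_0>0$ and a potential $V\not\equiv0$ such that
$$
N_{\rm cell}(A,s_0)\leq(a_n+\eps')s_0^{n-1}\,,\qquad N_{\rm bulk}(V)\leq(b_n+\eps')\Big(\int_QV\Big)^{n/2}.
$$

{\bf Step 1.} We modify the boundary of $\Pi$. Let $\ell:=s_0/s$. Tile each facet, except for an $O(\ell)$-neighbourhood of its relative boundary, with the middle sections of cubes of side $\ell$. We can arrange that all these open cubes are disjoint and that $\Pi$ coincides with a half-space near each of them. In each cube, replace $\Pi$ by the corresponding scaled copy of $A$.

The result is a connected Lipschitz domain $\Pi_s$ with $|\Pi_s|\to1$, and the Lipschitz character of $s\Pi_s$ is bounded. There are at most $|\partial\Pi|\ell^{1-n}$ cubes. On each of them, the form $\int|\nabla u|^2-s\int_{\partial\Pi_s}u^2$ has index $N_{\rm cell}(A,s_0)$. The part $\Gamma$ of $\partial\Pi_s$ not covered by the closed cubes lies in $O(s^{n-2})$ balls of radius $1/s$.

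\smallskip

{\bf Step 2.} We add a potential. If $m=0$, put $V_s:=0$. Otherwise define $\ell'$ by $(\ell')^{-2}\int_QV=ms^{\frac{2(n-1)}n}$. Consider the cubes of a grid of mesh $\ell'$ which lie in $\Pi$ at distance more than $\sqrt n\,\ell$ from $\partial\Pi$. On each of them let $V_s$ be a translate of $(\ell')^{-2}V(\cdot/\ell')$, and let $V_s=0$ elsewhere. The number of these cubes is $(1-o(1))(\ell')^{-n}$. Thus
$$
\int V_s=(1-o(1))ms^{\frac{2(n-1)}n},
$$
and the Neumann indices of these cubes add up to at most $(b_n+\eps')m^{n/2}s^{n-1}$.

Let $J$ be the index of
\begin{equation}\label{model}
(1+\eps')\int_{\Pi_s}|\nabla u|^2-s\int_{\partial\Pi_s}u^2-\int_{\Pi_s}V_su^2.
\end{equation}
We split this form over the two families of cubes, and use the remaining term $\eps'\int|\nabla u|^2$ to handle $\Gamma$ by (F3). By (F2), for small $\eps'$ and large $s$,
$$
J\leq\big((a_n+\eps')|\partial\Pi|+(b_n+\eps')m^{n/2}\big)s^{n-1}+O(s^{n-2})\leq(a_nI_n+b_nm^{n/2}+\eps)s^{n-1}.
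$$

{\bf Step 3.} With $s$ now fixed, we replace the potential by holes. This is the homogenisation of \cite{GHL,GKL}; we recall the short argument for the one inequality that we need. Let $\beta:=V_s/s$ and take a grid of small mesh $\eta$. From each grid cube $T$ with $\int_T\beta>0$, remove the closed concentric ball $B_T$ with $|\partial B_T|=\int_T\beta$. Its radius $\rho_T$ is $O(\eta^{\frac n{n-1}})$. The resulting domain $\Omega^\eta$ satisfies
$$
|\Omega^\eta|\to|\Pi_s|\quad{\rm as\ }\eta\to0\,,\qquad|\partial\Omega^\eta|\geq\int\beta=(1-o(1))ms^{\frac{n-2}n}.
$$
Let $u_T$ be the mean of $u$ on $T$. The trace inequality on $B_T$ and the Sobolev--Poincar\'e inequality on $T$ give $\int_{\partial B_T}|u-u_T|^2\leq C\rho_T\int_T|\nabla u|^2$. Therefore
$$
\sum_T\int_{\partial B_T}u^2-\int\beta u^2\to0\qquad{\rm as\ }\eta\to0,
$$
uniformly on bounded subsets of $H^1(\Pi_s)$.

Suppose that $\sigma_{J+1}(\Omega^\eta)\leq s'<s/(1+\eps')$ along a sequence $\eta\to0$. Extend the first $J+1$ eigenfunctions, orthonormal on $\partial\Omega^\eta$, into the holes; this multiplies their energy by at most a dimensional constant. The extensions are bounded in $H^1(\Pi_s)$. Their weak limits are orthonormal for the measure $\HH|_{\partial\Pi_s}+\beta\,dx$. By lower semicontinuity, on their span we have
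$$
\int_{\Pi_s}|\nabla u|^2\leq s'\Big(\int_{\partial\Pi_s}u^2+\int\beta u^2\Big).
$$
Then \eqref{model} is negative on a space of dimension $J+1$, which is impossible. Hence $\sigma_{J+1}(\Omega^\eta)>(1-\eps)s$ for small $\eta$.

\smallskip

It remains to smooth the Lipschitz domain $\Omega^\eta$. A bounded Lipschitz domain is a Hausdorff limit of smooth domains which satisfy a uniform cone condition and whose volumes and perimeters converge \cite[Theorem 1.12]{Ve}. Each Steklov eigenvalue converges along such a sequence \cite{Bo}. A sufficiently close smooth approximation of $\Omega^\eta$ has all the required properties. \qed

\begin{rem}\label{open}
By \eqref{bounds}, $a_n$ and $b_n$ agree with the Weyl constants $w_{n-1}$ and $w_n$ up to factors polynomial in $n$. We do not know whether $a_n=w_{n-1}$ or $b_n=w_n$ for some $n\geq3$. By Theorem \ref{main} with $\theta=0$, the first equality holds exactly when the round ball itself is asymptotically maximal for the volume normalisation. If $a_n<w_{n-1}$, then maximising domains still converge to a ball, but their boundaries must carry a non-trivial microstructure. Corrugated boundaries do appear in the planar computations of \cite{AKO}.
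\end{rem}

\end{document}
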